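\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\title{Nonshellable matroid polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is a long-standing question whether the Las Vergnas complex of every acyclic oriented matroid is shellable.
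We show that the answer is negative.
There are nonshellable matroid polytopes of every rank $r\geq 6$, and for $r\geq 7$ they can be chosen simplicial.
So the theorem of Bruggesser and Mani does not extend to oriented matroids.
The example of rank six comes from a planar line arrangement whose triple points are resolved into impossible triangles.
We also obtain nonshellable zonotopal tilings, and simple topes without an abstract objective function.
\end{abstract}

\maketitle

\section{Introduction}

Much of the combinatorial theory of convex polytopes depends only on the signs of determinants, and thus it carries over to oriented matroids; cf.\ \cite[Chap.~9]{OM}.
An acyclic oriented matroid of rank $r$ has faces, and these form a regular cell decomposition of the $(r-2)$-sphere, the \emph{Las Vergnas complex}.
If every element is a vertex, the oriented matroid is called a \emph{matroid polytope}.
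In the realizable case the Las Vergnas complex is the boundary of a convex polytope, which is shellable by the theorem of Bruggesser and Mani \cite{BM}.
The dual sphere, known as the Edmonds--Mandel complex, is shellable for every oriented matroid \cite[Thm~4.3.5]{OM}.
Whether the Las Vergnas complex itself is always shellable has remained open.
The problem is discussed in \cite{OM}, and Kleinschmidt and Onn \cite{KO} expected a negative answer.
More recently it was recorded as open by He, Simpson and Xie \cite[Rem.~4.5]{HSX} and by Balla, Joswig and Weis \cite{BJW}, whose study of shellability and duality is our starting point.

Here we solve this problem.
We construct a matroid polytope of rank six which is not shellable (Theorem~\ref{thm:six}).
A second construction gives nonshellable matroid polytopes which are uniform, and hence simplicial, in every rank $r\geq 7$ (Theorem~\ref{thm:uniform}).
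Up to rank four the Las Vergnas complex has dimension at most two, and it is shellable.
So five is the only rank for which the general question is left undecided.

It has long been known why the proof of Bruggesser and Mani fails.
Their shellings sort the vertices of the polar polytope by a linear function, but the objective function of an oriented matroid program may increase around a cycle \cite{Fukuda,Mandel}.
Such a cycle rules out only one candidate for a shelling, and we need to rule out all orderings of the facets.
To this end we start from a convex polytope which contains a large grid of facets.
Every shelling is forced to behave like a linear function somewhere in the grid, although we cannot tell where, or in which direction.
For each possible place and direction we subdivide one facet, in a nonrealizable way, so that this behavior produces a cycle.

The examples are lifts of realizable oriented matroids, once an interior point is added.
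Consequently, zonotopal tilings need not be shellable (Corollary~\ref{cor:tilings}).
Moreover, a simple cell of a pseudosphere arrangement need not admit any abstract objective function (Corollary~\ref{cor:aof}).

\subsection*{Related work}
A matroid polytope which has a polar is shellable, but Billera and Munson \cite{BilleraMunson} showed that polars need not exist.
Hochst\"attler and Wilhelmi \cite{HW} obtained shellings for Euclidean oriented matroids, which are those without the cycles mentioned above.
Kleinschmidt and Onn \cite{KO} proved that all simplicial matroid polytopes are partitionable.
Athanasiadis \cite{Athanasiadis} proved that the zonotopal tilings of cyclic zonotopes are shellable.
Two other old conjectures, on simplicial topes and on mutations, were recently refuted by Gu and Knauer \cite{GK}.

Our method has several precursors.
The subdivision of a facet in Proposition~\ref{prop:patch} is a version of the local perturbations of Edmonds and Mandel \cite{Mandel} and of Fukuda and Tamura \cite{FT}.
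Many local modifications of one realizable object also occur in Liu's counterexample to the extension space conjecture \cite{Liu}.
The cube with a directed hexagon, which underlies Lemma~\ref{lem:cube}, is known from linear complementarity \cite{SW}.

\subsection*{Structure}
Section~\ref{sec:tools} collects what we need about shellings, and it explains how to subdivide a facet of an oriented matroid.
The example of rank six is built in Section~\ref{sec:six}, and the simplicial examples are built in Section~\ref{sec:uniform}.
These two sections are independent of each other.
Section~\ref{sec:tilings} contains the applications, and Section~\ref{sec:open} lists what remains open.

\section{Shellings of matroid polytopes}\label{sec:tools}

Our reference for oriented matroids is \cite{OM}.
A \emph{chirotope} of rank $r$ on a finite set $E$ is a nonzero alternating map $\chi:E^r\to\{+,-,0\}$ such that, for all $\sigma\in E^{r-1}$ and $\tau=(\tau_0,\dots,\tau_r)\in E^{r+1}$, the terms
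\begin{equation}\label{eq:GP}
  (-1)^i\,\chi(\sigma,\tau_i)\,\chi(\tau\setminus\tau_i), \qquad 0\leq i\leq r,
\end{equation}
either all vanish or include both signs.
The pair $\pm\chi$ defines an oriented matroid $\cM$.
It is \emph{uniform} if any $r$ distinct elements form a basis, and it is \emph{acyclic} if the all-positive sign vector is a covector.
A \emph{face} is the zero set of a nonnegative covector.
Faces of rank $r-1$ are \emph{facets}, and faces of rank $r-2$ are \emph{ridges}.

Let $\cM$ be acyclic.
Its proper faces are the cells of a regular cell decomposition $\Delta(\cM)$ of the $(r-2)$-sphere \cite[Thm~4.3.5]{OM}.
This is the Las Vergnas complex, and we call $\cM$ \emph{shellable} if $\Delta(\cM)$ is shellable as a regular cell complex \cite{Bjorner}.
If $\cM$ is uniform, then $\Delta(\cM)$ is simplicial.
We use only the following consequence of shellability.

\begin{definition}
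Consider a pure regular cell complex in which any two cells meet in a common face, possibly empty.
A \emph{weak shelling} is an injective real function $T$ on the maximal cells with the following property.
Whenever $T(F')<T(F)$, there is a maximal cell $F''$ with $T(F'')<T(F)$ such that $F\cap F''$ has codimension one and contains $F\cap F'$.
\end{definition}

In a shelling each maximal cell meets the union of its predecessors in a pure complex of codimension one.
So every shelling is a weak shelling.
For simplicial complexes the two notions agree.

\subsection{The order of the facets around a face}
For a proper face $\rho$ of $\cM$ let $\Gamma(\rho)$ be the graph whose nodes are the facets containing $\rho$, where two facets are adjacent if they share a ridge.
If $\rho$ has rank $r-3$, then $\Gamma(\rho)$ is a cycle.

\begin{lemma}\label{lem:levels}
Let $T$ be a weak shelling of $\Delta(\cM)$, let $\rho$ be a proper face, and let $\theta\in\RR$.
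\begin{enumerate}[a.]
\item The nodes of $\Gamma(\rho)$ with $T<\theta$ induce a connected or empty subgraph.
\item The same holds for the nodes with $T>\theta$, provided that $\rho$ has rank $r-3$ or that $\cM$ is uniform.
\end{enumerate}
\end{lemma}

\begin{proof}
Each node of $\Gamma(\rho)$, except for the first one, has an earlier neighbor.
This proves~a.
If $\Gamma(\rho)$ is a cycle, then b follows by taking complements.

Now let $\cM$ be uniform, and suppose that all neighbors of a node $F$ precede $F$.
In the induced shelling of the link of $\rho$ the simplex $F\setminus\rho$ is attached along its entire boundary.
Hence the simplices up to $F\setminus\rho$ carry a nonzero top-dimensional cycle modulo two.
As each ridge lies in exactly two facets and $\Gamma(\rho)$ is connected, that cycle is the whole link.
So $F$ is the last node, and every other node has a later neighbor.
\end{proof}

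\begin{lemma}\label{lem:four}
Let $T$ be a weak shelling of $\Delta(\cM)$, and let $\rho$ be a face of rank $r-3$.
Then $T$ has exactly one local minimum and one local maximum on the cycle $\Gamma(\rho)$.
Moreover, suppose that $F_1,F_2,F_3,F_4$ lie on $\Gamma(\rho)$ in this cyclic order, with $T(F_1)<T(F_2)<T(F_3)<T(F_4)$.
Then $T$ increases along the arc from $F_2$ to $F_3$ which avoids $F_1$ and $F_4$.
\end{lemma}

\begin{proof}
The first claim is immediate from Lemma~\ref{lem:levels}.
Suppose that $F$ comes before $F'$ on the arc, and that $T(F)>T(F')$.
If $T(F)>T(F_3)$, then the set $\{T>T(F_3)\}$ contains $F$ and $F_4$, but neither $F_2$ nor $F_3$.
If $T(F')<T(F_2)$, then $\{T<T(F_2)\}$ contains $F'$ and $F_1$, but neither $F_2$ nor $F_3$.
Otherwise $\{T>T(F')\}$ contains $F$ and $F_4$, but neither $F_1$ nor $F'$.
In each case the set is disconnected, which contradicts Lemma~\ref{lem:levels}.
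\end{proof}

\subsection{Subdividing a facet}
Let $\psi$ be a chirotope of rank $r-1$ on a set $G$.
A \emph{lift} of $\psi$ is a chirotope $\lambda$ of rank $r$ on $G\cup\{g\}$, where $g$ is a new element, such that $\lambda(\sigma,g)=\psi(\sigma)$ for all $\sigma\in G^{r-1}$.
A \emph{cell} of the lift is a facet of $\lambda$ which does not contain $g$.

If $G$ is a facet of a chirotope $\chi$ on $E$, then $\psi(\sigma):=\chi(\sigma,e)$ does not depend on the choice of $e\in E\setminus G$.
This is the chirotope of the restriction to $G$.
Note that the next result does not ask for a common realization of $\chi$ and $\lambda$.
In our applications both will be realizable, but over different realizations of $\psi$.

\begin{proposition}\label{prop:patch}
Let $G$ be a facet of a chirotope $\chi$ of rank $r$ on $E$.
Suppose that the restriction $\psi$ to $G$ is uniform, and let $\lambda$ be a lift of $\psi$.
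Define $\chi'$ to agree with $\lambda$ on $G^r$, and with $\chi$ elsewhere.
Then $\chi'$ is a chirotope.
Its facets are the cells of $\lambda$ and the facets of $\chi$ other than $G$.
\end{proposition}

\begin{proof}
We check \eqref{eq:GP} for $\chi'$, and we may assume that neither $\sigma$ nor $\tau$ has a repeated entry.
Let $k$ be the number of entries of $\tau$ outside $G$.

First let $\sigma\subseteq G$.
If $k\leq 1$, then we rename the entry outside $G$, if any, to $g$.
This turns the condition into the one for $\lambda$.
If $k\geq 2$, then the second factors in \eqref{eq:GP} are the same as for $\chi$, and so are the terms with $\tau_i\notin G$.
For $\chi$ all other terms vanish.
Hence, if one term with $\tau_i\notin G$ is nonzero, both signs occur.
Otherwise $\chi(\tau\setminus\tau_i)=0$ for all $\tau_i\notin G$, because $\psi(\sigma)\neq0$.
If $\tau$ were spanning, its unique circuit would thus consist of at most $r-1$ elements of $G$.
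This is impossible, as $\psi$ is uniform.
So all terms vanish.

Now let $\sigma\not\subseteq G$.
Then $Y:=\chi'(\sigma,\cdot)$ equals $\chi(\sigma,\cdot)$, and we may assume $Y\neq0$.
The zero set of $Y$ is a hyperplane other than $G$, whence $Y|_G$ is a nonzero covector of $\psi$.
If $k\geq2$, no term has changed.
If $k=1$, the signs $(-1)^i\chi'(\tau\setminus\tau_i)$ with $\tau_i\in G$ form a circuit of $\psi$.
Its support spans $G$, so it meets the support of $Y$, and both signs occur by orthogonality.
If $k=0$, these signs are all zero, or they form a circuit of $\lambda$ which avoids $g$.
Such a circuit is a vector of the contraction $\lambda/g=\psi$, and so it is orthogonal to $Y|_G$.

Finally, the cocircuits $\chi'(\sigma,\cdot)$ with $\sigma\not\subseteq G$ are the cocircuits of $\chi$ whose zero set differs from $G$.
Those with $\sigma\subseteq G$ are the cocircuits of $\lambda$ which are nonzero at $g$, with the sign at $g$ copied to all of $E\setminus G$.
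This gives the facets.
\end{proof}

Only zeros of $\chi$ are changed, and only on tuples inside $G$.
So we can subdivide several pairwise disjoint facets one after the other.

\section{A nonshellable matroid polytope of rank six}\label{sec:six}

Let $V$ be the six-dimensional space of real polynomials of degree at most two on $\RR^2$.
We use the same symbol for a line and for an affine function defining it.
For a line $\ell$ let $V_\ell$ be the three-dimensional subspace of the multiples of $\ell$.
If two lines $k$ and $\ell$ cross in a point, then $V_k+V_\ell$ is the five-dimensional space of all polynomials in $V$ which vanish there.

We will represent $\ell$ by a basis $R_\ell$ of $V_\ell$ whose elements are close to $\ell^2$.
Evaluating at the crossing points of an arrangement then yields nonnegative covectors, and so the crossing points become facets.
The facets of the triple points are the ones to be subdivided.

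\subsection{An impossible triangle}
Throughout this subsection indices are taken modulo three.
Let $d_1,d_2,d_3\in\RR^2$ be pairwise independent vectors with sum zero.
There are linear forms $\ell_1,\ell_2,\ell_3$, again with sum zero, such that
\begin{equation}\label{eq:lines}
  \ell_i(sd_i)=0,\qquad \ell_{i+1}(sd_i)=s,\qquad \ell_{i-1}(sd_i)=-s .
\end{equation}
Let $U\subset V$ be the space of polynomials which vanish at the origin.

\begin{lemma}\label{lem:triangle}
Let $\delta>0$ and $(a_1,a_2,a_3)=(3\delta,-2\delta,\delta)$.
There are bases $R_i$ of $V_{\ell_i}$, with elements arbitrarily close to $\ell_i(\ell_i+a_i)$, such that the chirotope of $R_1\cup R_2\cup R_3$ in $U$ is uniform and has a lift with the cells $R_1\cup R_2$, $R_2\cup R_3$ and $R_3\cup R_1$.
\end{lemma}

\begin{proof}
For $b\in[-1,1]$ and $\epsilon>0$ we set $(b_1,b_2,b_3)=(2,b,2)$ and
\[
  m_{ij} = \ell_i+b_i+j\epsilon+j^2\epsilon^2\ell_{i+1},\qquad
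  R_i(b) = \{\,\ell_i m_{ij}\mid j=-1,0,1\,\} .
\]
The set $R_i(b)$ is a basis of $V_{\ell_i}$.
As $\epsilon\to0$, each of its elements tends to $p_i=\ell_i(\ell_i+b_i)$, and the span of any two of them tends to $\langle\ell_i,\ell_i^2\rangle$.

Five of the nine polynomials are distributed among the three sets as $(3,2,0)$, $(3,1,1)$ or $(2,2,1)$.
We claim that in each case the limits of the three spans form a direct sum.
In the first two cases we factor out the summand $V_{\ell_i}$, by restricting to the line $\RR d_i$.
In the first case there remain $s$ and $s^2$.
In the second case there remain $s^2+b_{i+1}s$ and $s^2-b_{i-1}s$, which are independent since $b_{i+1}+b_{i-1}>0$.
In the third case the claim holds because $\ell_1^2,\ell_2^2,\ell_3^2$ are independent.
By compactness, for small $\epsilon$ the nine polynomials have a uniform chirotope for all $b\in[-1,1]$.
This chirotope $\psi$ is thus independent of $b$.

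We find the lift at $b=1$.
Consider the nine polynomials $(\ell_i+\eta)m_{ij}$ and the constant $g=1$ in $V$, for a small $\eta>0$.
Modulo constants this is a small perturbation of the previous configuration, and so it defines a lift of $\psi$.
At the point where $\ell_{i-1}=\ell_{i+1}=-\eta$ we have $\ell_i+\eta=3\eta>0$ and $m_{ij}>0$, while the other six polynomials vanish.
These six span a hyperplane of $V$.
Hence the lift has the three required cells.

We find the bases at $b=-1$.
For $h\in U$ write $h(sd_i)=u_is+w_is^2$.
This identifies $U$ with the subspace $u_1+u_2+u_3=0$ of $\RR^6$, and $V_{\ell_i}$ is given by $u_i=w_i=0$.
For any $\mu_i\neq0$ and any $\kappa_i$ the substitution $w_i\mapsto\mu_iw_i+\kappa_iu_i$ defines an automorphism $\Theta$ of $U$ which preserves each $V_{\ell_i}$.
We determine its coefficients from
\[
  \mu_i/b_{i+1}+\kappa_i = 1/a_{i+1},\qquad \mu_i/b_{i-1}-\kappa_i = 1/a_{i-1} .
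\]
There is a solution with $\mu_i\neq0$, since no two of the $a_j$ and no two of the $b_j$ sum to zero.
By \eqref{eq:lines} the map $\Theta$ sends $\ell_j+\ell_j^2/b_j$ to $\ell_j+\ell_j^2/a_j$ for each $j$.
Therefore, $(a_j/b_j)\,\Theta(p_j)=\ell_j(\ell_j+a_j)$.
All three factors $a_j/b_j$ are positive.
So the bases $R_j=(a_j/b_j)\,\Theta(R_j(-1))$ have the chirotope $\pm\psi$.
As $\Theta$ does not depend on $\epsilon$, their elements are as close to $\ell_j(\ell_j+a_j)$ as we wish.
\end{proof}

\subsection{Matroid polytopes from line arrangements}
We call a finite arrangement $\cL$ of directed lines in $\RR^2$ \emph{admissible} if the following holds.
No four lines meet in a point, and each line contains at most one triple point.
At each triple point the three directions lie in a common open half-plane.
Finally, some four lines cross pairwise in six double points.
Parallel lines are allowed.

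\begin{proposition}\label{prop:lines}
Let $\cL$ be admissible.
There is a matroid polytope $\cM$ of rank six whose ground set is partitioned into three-element faces $R_\ell$ of rank three, one for each $\ell\in\cL$, with the following properties.
\begin{enumerate}[a.]
\item If $k$ and $\ell$ cross, then $F(k,\ell):=R_k\cup R_\ell$ is a facet.
\item For each $\ell$ there is a linear order $<_\ell$ of the facets $F(k,\ell)$ which refines the order of the crossing points along $\ell$, and which induces their cyclic order on $\Gamma(R_\ell)$.
\item The lines through any triple point can be labeled such that
\[
  F(\ell_1,\ell_2) \ <_{\ell_1}\ F(\ell_1,\ell_3) \ <_{\ell_3}\ F(\ell_2,\ell_3) \ <_{\ell_2}\ F(\ell_1,\ell_2) .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
At a triple point let $\ell_1$ be the line whose direction lies between the other two.
Then there are direction vectors $-d_1,d_2,d_3$ of the three directed lines with $d_1+d_2+d_3=0$.
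Taking the triple point as the origin, we normalize the equations as in \eqref{eq:lines}, and we set $a_{\ell_i}=a_i$ as in Lemma~\ref{lem:triangle}.
For a line without a triple point we set $a_\ell=0$.
Let $q_\ell=\ell(\ell+a_\ell)$.
We first choose $\delta$ small, and then we choose bases $R_\ell$ of $V_\ell$ with elements sufficiently close to $q_\ell$.
At the triple points we take the bases from Lemma~\ref{lem:triangle}.
Let $\chi$ be the chirotope of all these polynomials; it has rank six.

For small $\delta$ the polynomial $q_\ell$ is positive at each crossing point outside $\ell$, and hence so are the elements of $R_\ell$.
Thus, for each crossing point, the union of the sets $R_\ell$ over the lines through that point is a facet of $\chi$.
The facets of the triple points are pairwise disjoint.
We subdivide them by Proposition~\ref{prop:patch}, with the lifts from Lemma~\ref{lem:triangle}.
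The result is $\cM$, and it satisfies~a.
It has two disjoint facets, so it is acyclic.
Each $R_\ell$ is independent, and it is an intersection of two facets.
So $R_\ell$ is a face of rank three, and its three elements are vertices.

Now fix $\ell$, parametrized by $s$ in its given direction.
For a line $k$ crossing $\ell$ the restriction of $q_k$ to $\ell$ is a positive multiple of $(s-s_k)(s-s_k')$.
Here $s_k$ is the zero of $k$, and $s'_k$ is the zero of $k+a_k$.
We order the facets $F(k,\ell)$ by the numbers $s_k'$.
For small $\delta$ this refines the order of the crossing points.
At a triple point the functions $\ell_{i+1}+a_{i+1}$ and $\ell_{i-1}+a_{i-1}$ vanish on $\ell_i$ at $-a_{i+1}d_i$ and at $a_{i-1}d_i$, respectively.
The vector from the former point to the latter is $(a_{i-1}+a_{i+1})d_i$.
For $i=1,2,3$ it equals $-\delta d_1$, $4\delta d_2$ and $\delta d_3$, so it always points in the direction of $\ell_i$.
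Hence $<_\ell$ has no ties, and c holds.

It remains to identify the cyclic order.
The nodes of $\Gamma(R_\ell)$ are the edges of the acyclic oriented matroid $\cM/R_\ell$ of rank three, and the edges $R_k$ are pairwise disjoint.
The vertices of an acyclic oriented matroid of rank three have the chirotope of a convex polygon.
So the cyclic order of three facets $F(k_j,\ell)$ is given by the sign of $(R_\ell,h_1,h_2,h_3)$, where $h_j$ is a vertex of the edge $R_{k_j}$.
This tuple involves four lines, and thus its sign is the same as in $\chi$.
Up to a sign which depends only on $\ell$, it is the orientation of the three points
\[
  (s_k+s_k',\ s_ks_k')\in\RR^2,\qquad k=k_1,k_2,k_3,
\]
provided that they are not collinear.
Suppose that $s'_{k_1}<s'_{k_2}<s'_{k_3}$.
If the three $s_k$ are distinct, then the points are close to three points of the parabola $(2s,s^2)$, in increasing order.
So the orientation is positive.
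If two of the $s_k$ agree, then the two lines are consecutive in our order, and we may translate the parameter so that the common value is zero.
The two points are then $(s'_k,0)$, and the third one lies above the horizontal axis.
Again the orientation is positive.
This proves~b.
\end{proof}

In the plane, the sides of a triangle cannot run cyclically while all three point into one half-plane.
Property~c says that $\cM$ contains such a triangle at each triple point.
We now place enough of them to obstruct every shelling.

\begin{theorem}\label{thm:six}
There is a matroid polytope of rank six, with $27612$ vertices, whose Las Vergnas complex has no weak shelling.
In particular, it is not shellable.
\end{theorem}

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=1.05]
  \draw[gray] (-1.8,0)--(3,0) node[right,black] {$y_1$};
  \draw[gray] (-1.8,2)--(3,2) node[right,black] {$y_2$};
  \draw[gray] (0,3.6)--(0,-.6) node[below,black] {$x_1$};
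  \draw[gray] (2,3.6)--(2,-.6) node[below,black] {$x_2$};
  \draw[very thick] (-1,0)--(0,0)--(0,2)--(2,2)--(2,3);
  \draw[->] (-1.4,-.4)--(2.5,3.5);
  \fill (-1,0) circle (2pt) node[above left] {$c_1$};
  \fill (0,1) circle (2pt) node[above left] {$c_2$};
  \fill (1,2) circle (2pt) node[above left] {$c_3$};
  \fill (2,3) circle (2pt) node[above left] {$c_4$};
  \filldraw[fill=white] (.5,1.5) circle (2.2pt) node[below right] {$o$};
\end{tikzpicture}
\caption{A staircase, and one of the three lines through its triple point $o$.}
\label{fig:staircase}
\end{figure}

\begin{proof}
We start with the $78$ \emph{grid lines} $x=6i+e$ and $y=6i+e$, where $1\leq i\leq13$ and $e\in\{-1,0,1\}$.
A \emph{block} is an open axis-parallel square of side length six with center $(6i,6j)$, where $1\leq i,j\leq13$.
Each of the $169$ blocks meets three vertical and three horizontal grid lines.

In each block consider all choices of two vertical grid lines, at $x_1<x_2$, and of an ordered pair of horizontal grid lines, at $y_1\neq y_2$.
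There are $18$ choices.
With $u=(x_2-x_1)/2$ and $v=(y_2-y_1)/2$, the four points
\begin{equation}\label{eq:stairs}
  (x_1-u,\,y_1),\quad (x_1,\,y_1+v),\quad (x_1+u,\,y_2),\quad (x_2,\,y_2+v)
\end{equation}
lie in the block, and they lie on a directed line, in this order; see Figure~\ref{fig:staircase}.
For each choice we pick a generic point $o$ near the midpoint between the second and the third point.
We add three generic directed lines through $o$ which are close to the line through \eqref{eq:stairs}.
The resulting arrangement is admissible, and it has $78+3\cdot18\cdot169=9204$ lines.
Let $\cM$ be the matroid polytope from Proposition~\ref{prop:lines}, which has $3\cdot9204=27612$ vertices.

Suppose that $T$ is a weak shelling of $\Delta(\cM)$.
For a grid line $\ell$, the crossings inside one block span an arc of the cycle $\Gamma(R_\ell)$, and the arcs of distinct blocks are disjoint.
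By Lemma~\ref{lem:four} the function $T$ is monotone on all but at most two of these arcs.
Since $2\cdot78<169$, there is a block in which $T$ is monotone along all six grid lines.

In this block $T$ increases in the same direction along two of the horizontal lines, and the same holds for two of the vertical lines.
Let the latter be at $x_1<x_2$.
We label the former by $y_1,y_2$ such that the vertical direction from $y_1$ to $y_2$ and the horizontal direction from $x_1$ to $x_2$ are both increasing or both decreasing.
Let $o$ be the triple point of this choice, and let $\ell$ be one of its three lines.
Denote by $c_1,\dots,c_4$ the crossings of $\ell$ with the four chosen grid lines, near the points \eqref{eq:stairs}.
Then $T$ is monotone along the staircase
\[
  c_1,\ (x_1,y_1),\ c_2,\ (x_1,y_2),\ c_3,\ (x_2,y_2),\ c_4 .
\]
By Lemma~\ref{lem:four} it is monotone, in the same sense, along the arc of $\Gamma(R_\ell)$ from $c_2$ to $c_3$.
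This arc contains the two facets $F(k,\ell)$ at $o$.
The sense is the same for all three lines through $o$.
So $T$ strictly increases, or strictly decreases, around the cycle in Proposition~\ref{prop:lines}.c, which is absurd.
\end{proof}

\section{Nonshellable simplicial matroid polytopes}\label{sec:uniform}

The facets $F(k,\ell)$ are not simplices, and the proof above relies on the fact that each of them contains both $R_k$ and $R_\ell$.
A perturbation into general position destroys this property.
For a simplicial example we thus need a different construction, which is easier to describe on the polar side.
If a polytope $P\subset\RR^6$ is given by affine inequalities, then these form an acyclic oriented matroid of rank seven.
Its facets are the \emph{active sets} of the vertices of $P$, that is, the sets of inequalities which are tight at a vertex.

\subsection{A twisted cube}
The following cone takes the place of the impossible triangle.

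\begin{lemma}\label{lem:cube}
There is a set $G$ of nine linear forms on $\RR^2\times\RR^4$ with a uniform chirotope, a uniform lift $\lambda$ of it, cells $\sigma_j$ of $\lambda$ and four-element sets $\rho_j\subset\sigma_j\cap\sigma_{j+1}$, for $j\in\ZZ/6$, such that the following holds.
Let $C$ be the cone on which all forms in $G$ are nonnegative.
\begin{enumerate}[a.]
\item The last four coefficients of each form in $G$ are positive.
\item The face $C_j$ of $C$ defined by $\rho_j$ is two-dimensional, and it projects isomorphically onto a cone $Y_j\subset\RR^2$ with $(0,1)$ in its interior.
\item Call an extreme ray of $C_j$ incoming or outgoing if its first coordinate is negative or positive, respectively.
Let $h_j^-$ and $h_j^+$ be the unique forms in $G\setminus\rho_j$ which vanish on these two rays.
The cells of $\lambda$ containing $\rho_j$ form a path.
It starts at a cell containing $h_j^-$, passes from $\sigma_j$ to $\sigma_{j+1}$, and ends at a cell containing $h_j^+$.
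\end{enumerate}
\end{lemma}

\begin{proof}
We work in $\RR^6$ with coordinates $x_i,t_i$, where $i\in\ZZ/3$, and we change coordinates at the end.
Our nine functions are the six coordinates and
\[
  w_i = \gamma+x_i-\alpha x_{i+1}-\beta x_{i-1}+(Nt)_i ,\qquad i\in\ZZ/3 .
\]
Here $N$ is a generic matrix close to the matrix $N_0$ given by $(N_0t)_i=t_{i+1}+2t_i+3t_{i-1}$.
After fixing $N$ we choose a small $\epsilon>0$.
Requiring the nine functions to be nonnegative defines
\begin{align*}
  \text{the cone } C \quad&\text{for}\quad (\alpha,\beta,\gamma)=(2-\epsilon,\,2+\epsilon,\,0),\\
  \text{a polyhedron } K \quad&\text{for}\quad (\alpha,\beta,\gamma)=(2+\epsilon,\,2-\epsilon,\,1).
\end{align*}

\emph{The lift.}
Up to sign, the maximal minors of the nine functions together with the constant $g=1$ are the square minors, of all sizes, of the $3\times7$ coefficient matrix of the $w_i$.
Let $(\alpha,\beta,\gamma)=(2,2,1)$.
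Then the columns outside $N$ are $\one=(1,1,1)$ and $3e_i-2\cdot\one$.
As $N$ is generic, exactly three square minors vanish.
They have size two and involve the column $\one$, and for general $\alpha,\beta$ they equal $\pm(\alpha-\beta)$.
Hence, for small $\epsilon$, the forms of $C$ and the linear parts of the functions of $K$ have the same uniform chirotope.
Moreover, the functions of $K$ together with $g$ define a uniform lift $\lambda$ of it.
The cells of $\lambda$ are the active sets of the vertices of $K$.

We need six vertices of $K$, all with $t=0$:
\begin{align*}
  A_i:&\quad (x_{i-1},x_i,x_{i+1})=(0,\ 1/\alpha,\ 0), && w_{i-1}=0;\\
  B_i:&\quad (x_{i-1},x_i,x_{i+1})=\Bigl(\frac{\alpha-\beta}{\alpha^2+\beta},\ \frac{\alpha+1}{\alpha^2+\beta},\ 0\Bigr), && w_{i-1}=w_{i+1}=0.
\end{align*}
They lie in $K$ because $\alpha>\beta$ and $\epsilon$ is small.

\emph{Six two-dimensional faces.}
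Put
\[
  \rho_i'=\{t_{i-1},t_{i+1},x_{i+1},w_{i-1}\},\qquad \rho_i''=\{t_{i-1},t_{i+1},x_i,w_i\} .
\]
On the planes where these sets vanish we use $\xi=x_{i-1}$ as the horizontal coordinate and $t_i$ as the vertical one.
For $(\alpha,\beta,\gamma)=(2,2,0)$ and $N=N_0$ the remaining three functions read
\begin{align*}
  \rho_i':&\quad x_i=(t_i+\xi)/2, & w_i&=(5t_i-3\xi)/2, & w_{i+1}&=2t_i-3\xi;\\
  \rho_i'':&\quad x_{i+1}=t_i-\xi, & w_{i-1}&=3\xi-t_i, & w_{i+1}&=4t_i-3\xi.
\end{align*}
So the two faces are the cones $0\leq\xi\leq 2t_i/3$ and $t_i/3\leq\xi\leq t_i$.
The left and right rays of the first are cut out by $x_{i-1}$ and $w_{i+1}$.
Those of the second are cut out by $w_{i-1}$ and $x_{i+1}$.
This description is stable under small perturbations.
So it applies to the faces of $C$, and also to the unbounded edges of the corresponding faces of $K$.
The latter faces are unbounded polygons in the half-plane $t_i\geq0$.
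From left to right, the bottom edge runs from $A_i$ to $B_i$ for $\rho_i'$, and it runs from $A_{i+1}$ to $B_{i-1}$ for $\rho_i''$.

We evaluate $X=x_0+x_1+x_2$ on the rays of the two faces of $C$, at $t_i=1$.
For $\rho_i'$ the value is close to $1/2$ on the left and close to $3/2$ on the right.
For $\rho''_i$ both values are close to $1$, and on this face we have
\[
  \beta X = N_{ii}+(\beta-\alpha)x_{i+1} .
\]
Since $\beta>\alpha$ for $C$, the value on the right is strictly smaller than the value on the left.
Choose $c_i$ strictly between these two values, and let $f=X-\sum_i c_it_i$.
Then $f$ is negative on the left ray for $\rho_i'$ and on the right ray for $\rho''_i$, and it is positive on the other two rays.
Traverse each of the six polygons of $K$ from the side where $f$ is negative on $C$ to the other side.
The bottom edges are then directed as $A_i\to B_i$ and $B_{i-1}\to A_{i+1}$, and they form the cycle
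\[
  A_0\to B_0\to A_2\to B_2\to A_1\to B_1\to A_0 .
\]
Let $\sigma_j$ be the active sets of these vertices, in this order, and number the sets $\rho'_i,\rho_i''$ as $\rho_j$ accordingly.
This gives~c, once $f$ is made the first coordinate.

\emph{The coordinates.}
Pick a nonzero $\nu_j\in C_j$ with $f(\nu_j)=0$.
Only the four forms in $\rho_j$ vanish at $\nu_j$, and together with $f$ they are linearly independent.
Hence $C$ is full-dimensional, and $C\cap\{f=t_1=t_2=0\}$ has dimension three.
The cone $Z$ generated by the six vectors $\nu_j$ meets $\{t_1=t_2=0\}$ in a cone with only two generators.
So $Z$ is a proper closed subset of $C\cap\ker f$.
As $f$ takes both signs on $C$, there is an interior point $z$ of $C$ with $f(z)=0$ and $z\notin Z$.
Since $C$ is pointed, no nontrivial nonnegative combination of the $\nu_j$ lies on the line $\RR z$.
By Gordan's theorem there is a linear form $f'$ with $f'(z)=0$ and $f'(\nu_j)>0$ for all $j$.
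We take $(f,f')$ as the projection to $\RR^2$, which gives~b.
Its kernel contains $z$, so it has a basis of interior points of $C$.
Taking these as the last four basis vectors gives~a.
\end{proof}

\subsection{Cutting a product of three polygons}
Our grid is now three-dimensional, and we replace the pigeonhole argument by a Ramsey theorem.
We write $[n]=\{1,\dots,n\}$.
A real function on a product of ordered sets is \emph{lex-monotone} if it induces the lexicographic order, after the factors are permuted and some of them are reversed.

\begin{theorem}[Fishburn--Graham {\cite[Thm~1]{FG}}; see also \cite{BST}]\label{thm:FG}
There is an integer $n$ such that every injective real function on $[n]^3$ is lex-monotone on some product $S_1\times S_2\times S_3$ of four-element subsets of $[n]$.
\end{theorem}

Fix such an $n$, and let $m=3n^3+1$.
Let $D$ be a convex polygon whose vertices are labeled $1,\dots,mn$ in cyclic order.
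The vertices $m,2m,\dots,nm$ are called \emph{markers}.
We write the points of the product $D^3\subset\RR^6$ as $z=(z_1,z_2,z_3)$.
To the pairs $(k,p)\in[3]\times[n-1]^3$ we assign distinct numbers $e(k,p)\in[m-1]$.
Let $\Pi(k,p)$ be the two-dimensional face of $D^3$ on which $z_l$ is the vertex $mp_l+e(k,p)$, for both $l\neq k$.
Any two of these faces fix a common coordinate at different vertices, and so they are disjoint.

We cut $D^3$ with a copy of the cone $C$ from Lemma~\ref{lem:cube} near each $\Pi=\Pi(k,p)$.
Choose an interior point of $D$ which is separated from the other markers by the chord between the markers $mp_k$ and $m(p_k+1)$.
Let $\phi:\RR^2\to\RR^2$ be the affine map which sends this point to the origin, and which sends these two markers to $(-\eta,1)$ and $(\eta,1)$, respectively.
For small $\eta>0$ it maps all markers into the interior of each $Y_j$.
Let $s(z)\in\RR^4$ consist of the four facet inequalities of $D^3$ which are tight on $\Pi$, and let $\one\in\RR^4$ be the all-ones vector.
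Choose $\kappa$ so large that $u+\kappa\one$ is positive whenever $(y,u)$ lies in some $C_j$ and $y\in\phi(D)$.
The copy of $C$ is defined by the nine inequalities
\begin{equation}\label{eq:cut}
  h\bigl(\phi(z_k),\ s(z)/\delta-\kappa\one\bigr)\ \geq\ 0,\qquad h\in G .
\end{equation}
By Lemma~\ref{lem:cube}.a they hold strictly on $D^3$ outside a neighborhood of $\Pi$, which shrinks to $\Pi$ as $\delta\to0$.
We take $\delta>0$ so small that these neighborhoods are pairwise disjoint, and that each of them avoids all faces of $D^3$ which are disjoint from its face $\Pi$.
Let $P$ be the intersection of $D^3$ with all these cones.

On the copy of $C_j$, over $z_k\in D$, the vector $s(z)$ is positive and of order $\delta$.
So, for small $\delta$, the apex of the cone lies in the interior of $D^3$, and its active set consists of the nine inequalities \eqref{eq:cut}.
For the same reason $\rho_j$ defines a two-dimensional face $\Pi_j$ of $P$, which projects isomorphically onto the polygon $D\cap\phi^{-1}(Y_j)$.
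This has the following consequence.
\begin{itemize}
\item[$(*)$] The polygon $\Pi_j$ has one vertex over each marker, and these come in the cyclic order of $D$.
On the way from the marker $mp_k$ to the marker $m(p_k+1)$ its boundary runs along the incoming ray to the apex, and then along the outgoing ray.
\end{itemize}
After a small generic translation of each cone, which does not affect these properties, all vertices of $P$ other than the apices are simple.

\begin{theorem}\label{thm:uniform}
For every $r\geq7$ there is a uniform matroid polytope of rank $r$ which is not shellable.
\end{theorem}

\begin{proof}
We begin with $r=7$.
Perturb the inequalities of $D^3$ and of all the cones slightly and generically, subject to the condition that each cone keeps its apex.
The active sets of the vertices do not change, because a point of $P$ with six tight inequalities is a simple vertex or an apex.
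So we can still read them off from $P$.
Each inequality varies in a subspace of dimension at least six of the seven-dimensional space of affine functions.
Seven of these subspaces lie in a common hyperplane only if they all belong to one cone.
Therefore, after the perturbation, any seven inequalities which do not all belong to one cone are linearly independent.

The active sets of the apices are pairwise disjoint facets of the oriented matroid of the inequalities.
We subdivide each of them by Proposition~\ref{prop:patch}, with the lift $\lambda$ from Lemma~\ref{lem:cube}.
The result $\cM$ is uniform of rank seven.
Its facets are the active sets of the simple vertices of $P$ and the cells of the copies of $\lambda$.
Two of them are disjoint, so $\cM$ is acyclic.
If $\rho$ defines a face of $P$ which lies in the boundary of $D^3$, then $\Gamma(\rho)$ is the graph of that face.
The cycle $\Gamma(\rho_j)$ arises from the boundary of $\Pi_j$ by replacing the apex with the path in Lemma~\ref{lem:cube}.c.
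Indeed, the two ends of that path share the ridges $\rho_j\cup\{h_j^-\}$ and $\rho_j\cup\{h_j^+\}$ with the two neighbors of the apex.

Suppose that $T$ is a shelling of $\Delta(\cM)$.
The triples of markers are simple vertices of $P$.
By Theorem~\ref{thm:FG} there are sets $S_l=\{a_{l1}<a_{l2}<a_{l3}<a_{l4}\}$ of markers such that $T$ is lex-monotone on $S_1\times S_2\times S_3$.
We may assume that the first coordinate is the most significant one.
For $a\in S_1$ let $I_a$ be the smallest interval which contains the values of $T$ on $\{a\}\times S_2\times S_3$.
These four intervals are disjoint, and they increase or decrease with $a$.

Let $\Phi_a$ be the face of $P$ defined by $z_1=a$.
It arises from $D^2$ by cutting off small neighborhoods of some vertices, none of which has a marker as a coordinate.
Each vertex of $\Phi_a$ thus \emph{belongs} to one nearby vertex of $D^2$, and adjacent vertices belong to equal or adjacent vertices.
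Let $Q$ be the box $[a_{22},a_{23}]\times[a_{32},a_{33}]$ in the vertex grid of $D^2$.
We claim that
\begin{equation}\label{eq:box}
  T(v)\in I_a \quad\text{for each vertex $v$ of $\Phi_a$ which belongs to a point of $Q$.}
\end{equation}
Each side of $Q$ is an arc of a two-dimensional face of $D^3$ with two marker coordinates.
Such a face has not been cut, and $T$ is monotone on its four vertices in $S_1\times S_2\times S_3$.
By Lemma~\ref{lem:four} the function $T$ is monotone along each side of $Q$.
So its maximum $\theta$ on the boundary of $Q$ is attained at a corner of $Q$.
In particular, $\theta<\max I_a$, and the latter value is attained outside $Q$.
By Lemma~\ref{lem:levels} the vertices of $\Phi_a$ with $T>\theta$ induce a connected graph.
This graph avoids the boundary of $Q$, and hence it contains no vertex which belongs to a point of $Q$.
The same argument applies to the minimum, and \eqref{eq:box} follows.

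Now consider the cone at $\Pi(1,p)$, where $mp=(a_{12},a_{22},a_{32})$.
For each $j\in\ZZ/6$ and each $a\in S_1$ the vertex of $\Pi_j$ over $a$ lies in $\Phi_a$, and it belongs to a point of $Q$.
By \eqref{eq:box} the function $T$ is monotone on these four vertices of $\Pi_j$, in a sense which does not depend on $j$.
By $(*)$ the arc of $\Gamma(\rho_j)$ from the second to the third of them passes from $\sigma_j$ to $\sigma_{j+1}$.
Lemma~\ref{lem:four} yields $T(\sigma_j)<T(\sigma_{j+1})$ for all $j\in\ZZ/6$, or the reverse inequality for all $j$.
This is impossible, and so $\cM$ is not shellable.

To raise the rank, take a uniform lift $\cM'$ of $\cM$ with a new element $g$; it exists by duality from a generic extension \cite[\S7.2]{OM}.
Then $\cM'$ is acyclic, and $g$ is a vertex with link $\Delta(\cM)$.
Links in shellable simplicial complexes are shellable, whence $\cM'$ is not shellable.
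We repeat this until the rank is $r$.
Finally, we delete all elements which are not vertices.
All facets survive, so the sphere does not change, and we obtain a matroid polytope.
\end{proof}

\section{Zonotopal tilings and abstract objective functions}\label{sec:tilings}

We recall one direction of the Bohne--Dress theorem \cite{RZ}.
Let $\widehat\cM$ be an oriented matroid on $E\cup\{g\}$, where $g$ is not a loop, and suppose that $\widehat\cM/g$ is realized by nonzero vectors $v_e$.
Then the zonotopes
\[
  Z_X = \sum_{X_e=0}[-v_e,v_e]+\sum_{X_e\neq0}X_ev_e ,
\]
where $e$ ranges over $E$ and $X$ ranges over the covectors with $X_g=+$, are the cells of a tiling of the zonotope $\sum_e[-v_e,v_e]$.
The map $X\mapsto Z_X$ is an isomorphism of posets which reverses the order.

\begin{corollary}\label{cor:tilings}
There is a zonotopal tiling of a five-dimensional zonotope which is not shellable.
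In dimension six there is a nonshellable zonotopal tiling whose tiles are parallelepipeds.
\end{corollary}

\begin{proof}
Both of our constructions start from a vector configuration, of rank six or seven.
Before subdividing any facet, add a generic positive combination $g$ of all the vectors.
It lies in no facet.
So Proposition~\ref{prop:patch} applies as before, and it yields an extension $\widehat\cM$ of $\cM$ with the same facets.
No sign involving $g$ is changed, whence $\widehat\cM/g$ is realizable.

In the resulting tiling the all-positive covector is a vertex.
The cells containing it correspond to the nonzero nonnegative covectors, that is, to the proper faces of $\cM$.
A shelling of the tiling would therefore restrict to a weak shelling of $\Delta(\cM)$, which does not exist.
If $\cM$ is uniform of rank seven, each tile is generated by six vectors.
\end{proof}

The Edmonds--Mandel complex of a uniform acyclic oriented matroid is the boundary of a simple cell, or tope, in an arrangement of pseudospheres.
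An \emph{abstract objective function} is an ordering of its vertices with a unique local minimum on each nonempty face, including the cell itself.
Every simple polytope has one, and Kalai's reconstruction of a simple polytope from its graph rests on this fact \cite{Kalai}.

\begin{corollary}\label{cor:aof}
For every $d\geq6$ there is a simple $d$-dimensional tope without an abstract objective function.
\end{corollary}

\begin{proof}
Take the positive tope of the oriented matroid of rank $d+1$ from Theorem~\ref{thm:uniform}.
The graphs of its faces are the graphs $\Gamma(\rho)$.
Suppose that $T$ is an abstract objective function, and that $T(F')<T(F)$.
Then $F$ is not a local minimum on $\Gamma(F\cap F')$, and so it has an earlier neighbor there.
Hence $T$ is a shelling, which is a contradiction.
\end{proof}

\section{About rank five and constructibility}\label{sec:open}

A pure simplicial complex is \emph{constructible} if it is a simplex, or if it is the union of two constructible complexes of the same dimension whose intersection is constructible of codimension one.
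Shellable complexes are constructible.
The first constructible spheres which are not shellable were found only recently, by Benedetti and Menara \cite{BenedettiMenara}.

\begin{remark}
Our simplicial sphere of rank seven is constructible, too.
It arises from the boundary of a convex polytope, all of whose ridges are simplices, by replacing the facets which are not simplices.
Each of them is replaced by a regular triangulation of another realization of the same uniform oriented matroid.
This is a shellable ball with the same boundary.
Adding these balls and the remaining facets in the order of a shelling of the polytope shows constructibility.
\end{remark}

\begin{question}
Is every simplicial matroid polytope constructible?
\end{question}

We have not tried to minimize the number of vertices.
As for the rank, the impossible triangle of Section~\ref{sec:six} lives in a facet of rank five, and the cone of Section~\ref{sec:uniform} lives in a facet of rank six.
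So our constructions do not decide the following two cases.

\begin{question}
Is every matroid polytope of rank five shellable?
Is every uniform matroid polytope of rank six shellable?
\end{question}

\begin{thebibliography}{BLSWZ99}

\bibitem[Ath01]{Athanasiadis}
C.~A. Athanasiadis, \emph{Zonotopal subdivisions of cyclic zonotopes}, Geom. Dedicata 86 (2001), 37--57.

\bibitem[BJW25]{BJW}
G.~Balla, M.~Joswig and L.~Weis, \emph{Shellings of unbounded polyhedra}, arXiv:2506.07241.

\bibitem[BM26]{BenedettiMenara}
B.~Benedetti and G.~Menara, \emph{A constructible non-shellable $3$-sphere}, arXiv:2611.39748.

\bibitem[BM84]{BilleraMunson}
L.~J. Billera and B.~S. Munson, \emph{Polarity and inner products in oriented matroids}, European J. Combin. 5 (1984), 293--308.

\bibitem[Bj\"o84]{Bjorner}
A.~Bj\"orner, \emph{Posets, regular CW complexes and Bruhat order}, European J. Combin. 5 (1984), 7--16.

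\bibitem[BLSWZ99]{OM}
A.~Bj\"orner, M.~Las Vergnas, B.~Sturmfels, N.~White and G.~M. Ziegler, \emph{Oriented matroids}, 2nd ed., Cambridge University Press, 1999.

\bibitem[BM71]{BM}
H.~Bruggesser and P.~Mani, \emph{Shellable decompositions of cells and spheres}, Math. Scand. 29 (1971), 197--205.

\bibitem[BST19]{BST}
M.~Buci\'c, B.~Sudakov and T.~Tran, \emph{Erd\H{o}s--Szekeres theorem for multidimensional arrays}, arXiv:1910.13318.

\bibitem[FG93]{FG}
P.~C. Fishburn and R.~L. Graham, \emph{Lexicographic Ramsey numbers}, J. Combin. Theory Ser. A 62 (1993), 280--298.

\bibitem[Fuk82]{Fukuda}
K.~Fukuda, \emph{Oriented matroid programming}, PhD thesis, University of Waterloo, 1982.

\bibitem[FT88]{FT}
K.~Fukuda and A.~Tamura, \emph{Local deformation and orientation transformation in oriented matroids}, Ars Combin. 25A (1988), 243--258.

\bibitem[GK26]{GK}
Q.~Gu and K.~Knauer, \emph{Neither simpliciality nor mutation connectivity: conjectures of Las Vergnas and Cordovil--Las Vergnas fail}, arXiv:2609.15850.

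\bibitem[HSX23]{HSX}
X.~He, C.~Simpson and K.~Xie, \emph{Total positivity for matroid Schubert varieties}, arXiv:2310.18925.

\bibitem[HW]{HW}
W.~Hochst\"attler and M.~Wilhelmi, \emph{Vertex-shellings of Euclidean oriented matroids}, preprint.

\bibitem[Kal88]{Kalai}
G.~Kalai, \emph{A simple way to tell a simple polytope from its graph}, J. Combin. Theory Ser. A 49 (1988), 381--383.

\bibitem[KO95]{KO}
P.~Kleinschmidt and S.~Onn, \emph{Oriented matroid polytopes and polyhedral fans are signable}, in: Integer Programming and Combinatorial Optimization, Lecture Notes in Comput. Sci. 920, Springer, 1995.

\bibitem[Liu20]{Liu}
G.~Liu, \emph{A counterexample to the extension space conjecture for realizable oriented matroids}, J. Lond. Math. Soc. 101 (2020), 175--193.

\bibitem[Man82]{Mandel}
A.~Mandel, \emph{Topology of oriented matroids}, PhD thesis (supervised by J.~Edmonds), University of Waterloo, 1982.

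\bibitem[RZ94]{RZ}
J.~Richter-Gebert and G.~M. Ziegler, \emph{Zonotopal tilings and the Bohne--Dress theorem}, Contemp. Math. 178 (1994), 211--232.

\bibitem[SW78]{SW}
A.~Stickney and L.~Watson, \emph{Digraph models of Bard-type algorithms for the linear complementarity problem}, Math. Oper. Res. 3 (1978), 322--333.

\end{thebibliography}

\end{document}
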